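# Every near-extreme water wave is unstable: the cascade of crest instabilities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider steady irrotational gravity waves of the full Euler equations: periodic waves on water of finite or infinite depth, and solitary waves. Let ε be the dimensionless fluid speed at the crest, so that ε → 0 as the peaked wave of greatest height is approached. We prove that the linearized equations have at least (3κ/π) log(1/ε) − C positive eigenvalues, where κ tanh(πκ/2) = 1/√3 and C is an absolute constant. The eigenfunctions have the period of the wave, or decay if the wave is solitary. The eigenvalues occur at every scale between 1 and 1/ε. We also prove that every wave with small ε is nonlinearly orbitally unstable. No nondegeneracy assumption or numerical input is used.

## 1. Introduction

### 1.1 The problem and previous results

Tanaka [21] found numerically that steep periodic waves are unstable to perturbations of the same period, and that steep solitary waves are unstable. Later computations [5, 6, 11, 15] show further real eigenvalues appearing one after another as the wave steepens. It is conjectured that this cascade never ends (see [6] and the introduction of [8]).

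Motivated by this question, Natali, Pelinovsky and Wang [16] studied a local model. Its smooth waves are spectrally stable, while the spectrum of its peaked wave fills a vertical strip. For the Euler equations, the best previous results that I know are the following.

* Plotnikov [17] and Buffoni, Dancer and Toland [3] showed that the Morse index of the *steady* problem is unbounded near the highest wave. Shargorodsky [19] estimated it quantitatively. This does not by itself give instability, because the Hamiltonian of the evolution problem has infinitely many directions of each sign.
* Lin [13] obtained one growing mode for solitary waves in a sequence of parameter intervals approaching the highest wave. He assumes that the branch has no secondary bifurcations. He also announces an extension to periodic waves, which I have not seen.
* Dyachenko and Pelinovsky [8], following Saffman [18], proved under a nondegeneracy assumption that the zero eigenvalue gains multiplicity at extrema of the energy. The coefficients of their normal form are computed numerically. See also [7].
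* Small periodic waves are unstable to long-wave perturbations [4]. That is a different mechanism.

### 1.2 Setting

The fluid lies below $y=\eta(x,t)$ and is either infinitely deep or bounded by a flat bottom. In the frame of the wave its velocity potential is $cx+\Phi$, with $c>0$. Let $\psi=\Phi|_{y=\eta}$ and let $G(\eta)$ be the Dirichlet–Neumann operator. With a suitable origin for $y$, the equations for $U=(\eta,\psi)$ are

$$
\eta_t=-c\eta_x+G(\eta)\psi,\qquad
\psi_t=-c\psi_x-g\eta-\frac{\psi_x^2}{2}+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)} .
\tag{1.1}
$$

We write this as $U_t=F(U)$. A **regular wave** is a smooth stationary solution $U_*=(\eta_*,\psi_*)$ with the following properties.

* It is periodic, or it is solitary (finite depth and $\eta_*,\psi_*'\in H^\infty(\mathbb R)$).
* $\eta_*$ is even, $\psi_*$ is odd, and $\eta_*'<0$ between the crest $x=0$ and the next trough (or $+\infty$).
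* The horizontal velocity $c+\Phi_x$ is positive in the closed fluid domain.

Let $h\le\infty$ be the volume flux. Let $\ell$ be $c$ times the wavelength, with $\ell=\infty$ for a solitary wave. Let $q_c$ be the fluid speed at the crest. Put

$$
q_*=\big(3g\min(h,\ell/2)\big)^{1/3},\qquad \varepsilon=q_c/q_* .
$$

The classical global branches contain regular waves with arbitrarily small $\varepsilon$, and the limit $\varepsilon\to0$ gives a wave with a $120^\circ$ corner [1, 2, 10, 22].

Let $X^\sigma=H^\sigma\times H^\sigma$, taken over one period, or over $\mathbb R$ for a solitary wave. Let $A=DF(U_*):X^1\to X^0$. For a real interval $I$ put

$$
N(I)=\sum_{\lambda\in I}\dim\ker(\lambda-A).
$$

Let $\kappa\approx0.714$ be the positive root of $\kappa\tanh(\pi\kappa/2)=1/\sqrt3$.

### 1.3 Results

**Theorem 1 (the cascade).** *There is an absolute constant $C$ such that every regular wave with $\varepsilon\le1$ has the following properties.*

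*(a) Whenever $g/q_*\le\lambda_1\le\lambda_2\le g/q_c$,*

$$
N([\lambda_1,\lambda_2])\ \ge\ \frac{3\kappa}{\pi}\log\frac{\lambda_2}{\lambda_1}-C .
$$

*(b) No real eigenvalue exceeds $Cg/q_c$.*

In particular, there are at least $\frac{3\kappa}{\pi}\log\frac1\varepsilon-C$ positive eigenvalues. For an absolute constant $C_1$, every interval $[\lambda,C_1\lambda]\subset[g/q_*,g/q_c]$ contains one. For small $\varepsilon$ the largest is comparable to $g/q_c$. Thus, unlike in the model of [16], the smooth waves near the peaked wave are all unstable, and their spectra leave every vertical strip.

**Theorem 2 (nonlinear instability).** *There is an absolute constant $\varepsilon_0>0$ with the following property. Let $U_*$ be a regular wave with $\varepsilon<\varepsilon_0$, or any periodic regular wave having a positive eigenvalue. Then $A$ has a largest real eigenvalue $\lambda>0$, and (1.1) has an exact solution*

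$$
U(t)=U_*+\sum_{n\ge1}e^{n\lambda t}U_n,\qquad U_1\neq0 .
$$

*For every $\sigma$ the series converges in $X^\sigma$ on a half-line $t\le t_\sigma$.*

*Moreover, there is $d_0>0$ such that for every $\sigma$ and every $\delta>0$, some classical solution on an interval $[0,T]$ satisfies*

$$
\|U(0)-U_*\|_{X^\sigma}<\delta,\qquad \inf_{b\in\mathbb R}\|\eta(T)-\eta_*(\cdot-b)\|_{L^2}\ge d_0 .
$$

**Theorem 3 (arbitrary amplitude).** *A regular wave on deep water with Morse index $\mathcal M$ satisfies $N((0,\infty))\ge\mathcal M-2$.*

The Morse index is recalled in §8.

The formal theory of Longuet-Higgins and Fox [14] predicts that the energy has $\frac{3\kappa}{\pi}\log\frac1\varepsilon+O(1)$ extrema along the branch up to parameter $\varepsilon$. Numerically, each extremum creates one unstable eigenvalue. Theorem 1 therefore produces the full predicted number, up to a bounded error. I do not prove a matching upper bound on $N$, and I do not define a linearization at the peaked wave itself.

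**Method.** Reversibility turns the problem for real $\lambda$ into $S_\lambda m=0$, where $S_\lambda$ is self-adjoint. This operator has infinitely many directions of each sign, but the change of its signature between two values of $\lambda$ is finite. We estimate that change in the region where the flow is close to Stokes' corner flow.

Comparing even and odd indices goes back to Grillakis and Jones [9], for Schrödinger equations. Continuation in $\lambda$ was used for water waves by Lin [13]. The one deep external result we need is the following.

**Theorem U** (Amick, Fraenkel and Toland [1] with the bound $\pi/3$; Varvaruca [23] with $\pi/2$). *Suppose that $0<\inf\theta\le\sup\theta\le\pi/2$ on $(0,\infty)$ and*

$$
\theta(x)=\frac1{3\pi}\int_0^\infty\log\left|\frac{x+t}{x-t}\right|\frac{\sin\theta(t)}{\int_0^t\sin\theta}\,dt .
$$

*Then $\theta\equiv\pi/6$.*

## 2. The linearized equations

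Choose units with $g=1/3$ and $\min(h,\ell/2)=1$. Then $q_*=1$ and $q_c=\varepsilon$. Put $\nu=\varepsilon^3$.

The steady complex potential $u+iv$ maps the fluid conformally onto $-h<v<0$, with the crest at $0$. The surface is parametrized by $u\in\Gamma$, where $\Gamma=\mathbb R/\ell\mathbb Z$, or $\Gamma=\mathbb R$ for a solitary wave. We represent points of $\Gamma$ by $|u|\le\ell/2$.

Write the complex velocity as $qe^{i\Theta}$, so that $\Theta$ is the downward inclination of the flow. The function $\Theta$ is harmonic and odd in $u$. By the maximum principle, $0<\Theta<\pi/2$ for $0<u<\ell/2$ and $-h<v\le0$.

On the surface put $\rho=q^3$ and $J=q^{-2}$. Bernoulli's law and the Cauchy–Riemann equations give

$$
\rho'=\sin\Theta,\qquad \rho(0)=\nu,\qquad \Theta_v=\frac{\sin\Theta}{3\rho}\quad\text{on }v=0 .
\tag{2.1}
$$

Let $(W,B)=(q\cos\Theta,-q\sin\Theta)$ be the velocity on the surface. For a perturbation $(\dot\eta,\dot\psi)$ put $\varphi=\dot\psi-B\dot\eta$. The linearization of (1.1) has the standard form [12]

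$$
\dot\eta_t+(W\dot\eta)_x=G(\eta_*)\varphi,\qquad \varphi_t+W\varphi_x+(g+WB_x)\dot\eta=0 .
$$

We have $dx=JW\,du$. By conformal invariance, $G(\eta_*)\varphi\,dx=K\varphi\,du$, where $K=D\tanh(hD)$ and $D=-i\partial_u$. In deep water $K=|D|$. Since $h\ge1$,

$$
0\le|D|-K\le\min(|D|,1).
\tag{2.2}
$$

Put $f=W\dot\eta$. The map $(\dot\eta,\dot\psi)\mapsto(f,\varphi)$ is an isomorphism at every Sobolev level. It turns the eigenvalue problem for $A$ into

$$
T_\lambda f=K\varphi,\qquad T_\lambda\varphi=-Vf,
\tag{2.3}
$$

where

$$
T_\lambda=\partial_u+\lambda J,\qquad V=\frac{J(g+WB_x)}{W}=\frac{\cos\Theta}{3\rho}-\Theta' .
$$

On the surface, $g+WB_x=-P_y$, where $P$ is the pressure. The pressure is superharmonic, zero on the surface, and positive inside by the minimum principle. Hopf's lemma gives the Taylor sign condition $V>0$.

For a fixed wave, $J$, $V$ and their reciprocals are even, and are bounded together with all their derivatives. Translation invariance gives a solution of (2.3) at $\lambda=0$:

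$$
(f_0,\varphi_0)=(B,\,W-c),\qquad f_0\text{ odd},\quad\varphi_0\text{ even}.
\tag{2.4}
$$

In the travel time $d\tau=J\,du$ we have $T_\lambda=J(\partial_\tau+\lambda)$. Hence $T_\lambda:H^{\sigma+1}\to H^\sigma$ is invertible for $\lambda>0$, and

$$
\|T_\lambda^{-1}m\|_{H^{\sigma+1}}+\lambda\|T_\lambda^{-1}m\|_{H^\sigma}\le C(\sigma,U_*)\|m\|_{H^\sigma}\qquad(\lambda\ge1).
\tag{2.5}
$$

In §§3–6 all constants are absolute unless stated otherwise, and all estimates on the wave assume $\nu\le1$.

## 3. The shape of the crest

**Proposition 4.** *There is $\alpha\in(0,1/6]$ such that*

$$
C^{-1}\big(\nu+\min(|u|,1)\big)\le\rho\le\nu+|u|,\qquad 0<V\le C/\rho,
\tag{3.1}
$$

$$
\big|\sqrt3\,|u|V(u)-1\big|\le C\big(|u|^\alpha+(\nu/|u|)^\alpha\big)\qquad(0<|u|\le1).
\tag{3.2}
$$

*Proof.* By symmetry take $u>0$.

**Step 1: lower bounds.** Apply Green's formula in the quarter disc $\{u>0,\ v<0,\ u^2+v^2<1\}$, with the Neumann condition (2.1) on $v=0$. It gives

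$$
\Theta(u)=\int_0^1\mathcal G(u,t)\frac{\rho'(t)}{3\rho(t)}\,dt+H(u),\qquad
\mathcal G(u,t)=\frac1\pi\log\left|\frac{(u+t)(1-ut)}{(u-t)(1+ut)}\right| .
\tag{3.3}
$$

Here $H$ is the contribution of the circular arc, and $0\le H(u)\le2\arctan u$. The kernel is symmetric and positive. For $t<u\le\frac12$,

$$
\mathcal G(u,t)=\frac2\pi\Big(\operatorname{artanh}\frac tu-\operatorname{artanh}ut\Big)\ge\frac{3t}{2\pi u}.
$$

Let $r\le\frac12$ and $\mu=\min_{[r/2,r]}\Theta>0$. Restricting (3.3) to $[r/2,r]$ gives $\mu\ge r\sin\mu/(8\pi\rho(r))$. Hence $\rho(r)\ge r/(4\pi^2)$. Since $0\le\rho'\le1$, the bounds on $\rho$ in (3.1) follow.

Let $b=1/(16\pi^2)$. For $\nu/b\le u\le\frac12$, restricting (3.3) to $[bu,u]$ gives

$$
\Theta(u)\ge\frac b{2\pi}\log\frac{\rho(u)}{\rho(bu)}\ge\frac{b\log2}{2\pi}.
\tag{3.4}
$$

Also, since $\rho'(t)/\rho(t)\le C/t$ on $(0,1]$,

$$
\Theta(u)=\frac1{3\pi}\int_0^1\log\left|\frac{u+t}{u-t}\right|\frac{\sin\Theta(t)}{\rho(t)}\,dt+O(u)\qquad(u\le\tfrac12).
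\tag{3.5}
$$

**Step 2: derivative bounds.** We first show that $\rho\le4$. Suppose that $\rho>2$ somewhere. Then $\ell/2>1$, so $h=1$. Choose $u_1$ with $\rho(u_1)=1$; then $u_1+1<\ell/2$.

The function $\bar\Theta(u)=\int_{-1}^0(1+v)\Theta\,dv$ takes values in $[0,\pi/4]$ and tends to $0$ as $u\to\ell/2$. For $u\ge u_1$,

$$
\bar\Theta''=(\Theta-\Theta_v)|_{v=0}\ge\tfrac23\rho' .
$$

So $\bar\Theta$ is convex and nonincreasing there, and $-\bar\Theta'(u_1+1)\le\pi/4$. Integrating from $u_1+1$ gives $\rho\le2+3\pi/8<4$.

Consequently the lower half disc of radius $r=\rho(u_0)/4$ about any surface point $u_0$ lies in the fluid. On its diameter, $3r\le\rho\le5r$. Rescale it to radius one. Then $\Theta$ is a bounded harmonic function with bounded Neumann data, so it is uniformly Hölder continuous on a smaller half disc. Bootstrapping in (2.1) with Schauder estimates gives

$$
|\Theta'|\le C/\rho,\qquad|\Theta''|\le C/\rho^2 .
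\tag{3.6}
$$

This completes the proof of (3.1).

**Step 3: convergence to the corner.** We claim that for each $\delta>0$ there is $M_0\ge2$ such that $|\Theta-\pi/6|\le\delta$ on $[M_0\nu,1/M_0]$.

Otherwise there are waves and points $u_n\to0$ with $\nu_n/u_n\to0$ and $|\Theta_n(u_n)-\pi/6|>\delta$. By (3.6), a subsequence of $\Theta_n(u_n\,\cdot)$ converges locally uniformly on $(0,\infty)$ to a function $\theta\le\pi/2$. By (3.4), $\inf\theta>0$. Dominated convergence in (3.5) shows that $\theta$ solves the equation of Theorem U. Hence $\theta(1)=\pi/6$, a contradiction.

**Step 4: the rate.** Use the variable $s=\log u$, and put

$$
k(s)=\frac2{\pi^2}\log\coth\frac{|s|}2=\frac4{\pi^2}\sum_{n\ge1\text{ odd}}\frac{e^{-n|s|}}n,\qquad a(s)=e^{-s}\mathbf 1_{s>0}.
$$

Both kernels have integral one. Since $k$ is even and decreases in $|s|$,

$$
\|k-k*a\|_{L^1}\le\int_0^\infty e^{-z}\,2\int_{|s|<z/2}k\,ds\,dz=2\int k(s)e^{-2|s|}ds=\frac8{\pi^2}.
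$$

Now $\frac{\pi\sqrt3}{6}\cdot\frac8{\pi^2}=\frac4{\sqrt3\,\pi}<\frac34$. We can therefore fix $\beta\in(0,\frac13]$ with

$$
\frac{\pi\sqrt3}6\,\big\|e^{\beta|s|}(k-k*a)\big\|_{L^1}\le\frac34 .
\tag{3.7}
$$

Let $I=[s_0,s_1]=[\log(M_0\nu),-\log M_0]$, and suppose it is nonempty. Put

$$
\vartheta=(\Theta-\pi/6)\mathbf 1_I,\qquad w=e^{-\beta(s-s_0)}+e^{-\beta(s_1-s)},\qquad Y=\sup|\vartheta|/w<\infty .
$$

Note that $w(s-z)\le e^{\beta|z|}w(s)$. Since $\rho/u=\nu e^{-s}+a*\sin\Theta$, on $I$ we have

$$
2\sin\Theta=1+\sqrt3\,\vartheta+O(\delta Yw),\qquad 2\rho/u=1+\sqrt3\,a*\vartheta+O\big((\delta Y+1)w\big).
$$

Let $p=u\sin\Theta/\rho$ for $s<0$, and $p=0$ for $s>0$. Since $\rho/u\ge C^{-1}$ for $s<0$, it follows that on $I$

$$
p-1=\sqrt3\,(\vartheta-a*\vartheta)+O\big((\delta Y+1)w\big).
$$

This also holds off $I$, where $w\ge1$ and $p$ is bounded.

Equation (3.5) says that $\vartheta=\frac\pi6k*(p-1)+O(e^s)$ on $I$. By (3.7), $Y\le(\frac34+C\delta)Y+C$. Fixing $\delta$ small gives $Y\le C$. Thus

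$$
|\Theta-\pi/6|\le Cw_0,\qquad w_0=u^\beta+(\nu/u)^\beta,\qquad 0<u\le1 .
$$

Outside $I$, or if $I$ is empty, this bound is trivial.

For $\nu\le u\le1$, integration gives $2\rho/u=1+O(w_0)$. Interpolation with (3.6) on $[u/2,u]$ gives $|u\Theta'|\le Cw_0^{1/2}$. The formula for $V$ now yields (3.2) with $\alpha=\beta/2$. For $u<\nu$, (3.2) follows from (3.1). ∎

## 4. A self-adjoint family and a counting principle

All functions are real, and $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(\Gamma,du)$. Let $\mathcal H=L^2(\Gamma,du/V)$, with inner product $(\cdot,\cdot)$ and norm $\|\cdot\|$. Let $Rm(u)=m(-u)$, and let $\mathcal H_+$ and $\mathcal H_-$ be the even and odd subspaces. For $\lambda>0$ define

$$
S_\lambda=R\,\big(1+VT_\lambda^{-1}KT_\lambda^{-1}\big).
$$

This is a norm-continuous family of bounded operators on $\mathcal H$. The substitution $m=T_\lambda\varphi=-Vf$ in (2.3) shows that

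$$
\dim\ker S_\lambda=\dim\ker(\lambda-A).
$$

Because $J$ is even, $RT_\lambda=T_\lambda^*R$ in $L^2(du)$. Therefore

$$
(S_\lambda m,\tilde m)=(Rm,\tilde m)+\langle K\varphi,R\tilde\varphi\rangle,\qquad\varphi=T_\lambda^{-1}m,\quad\tilde\varphi=T_\lambda^{-1}\tilde m .
\tag{4.1}
$$

Since $K$ commutes with $R$, the operator $S_\lambda$ is self-adjoint. Write $S_\lambda[m]=(S_\lambda m,m)$. Call $\lambda$ *admissible* if

$$
|S_\lambda[m]-(Rm,m)|\le\tfrac12\|m\|^2
$$

on some closed subspace of finite codimension.

**Lemma 5.** *Suppose every $\lambda\in[\lambda_1,\lambda_2]$ is admissible. Then each such $S_\lambda$ is invertible if its kernel is trivial. Suppose further that $E\subset\mathcal H_+$ has dimension $n$, and that*

* *$S_{\lambda_1}\le0$ on a closed subspace $\mathcal N$ of codimension $j$ in $E\oplus\mathcal H_-$;*
* *$S_{\lambda_2}\ge0$ on a closed subspace $\mathcal P$ of codimension $n'$ in $\mathcal H_+$.*

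*Then $N([\lambda_1,\lambda_2])\ge n-n'-j$.*

*Proof.* By continuity and compactness, there is a finite-dimensional $R$-invariant space $\mathcal F=\mathcal F_+\oplus\mathcal F_-$ such that

$$
|S_\lambda[z]-(Rz,z)|\le\tfrac34\|z\|^2\qquad(z\in\mathcal F^\perp,\ \lambda_1\le\lambda\le\lambda_2).
$$

Enlarge $\mathcal F$ so that it contains $E$, $(E\oplus\mathcal H_-)\ominus\mathcal N$ and $\mathcal H_+\ominus\mathcal P$.

The compression of $S_\lambda$ to $\mathcal F^\perp$ is invertible. Its Schur complement $\Sigma_\lambda$ is a continuous family of symmetric matrices on $\mathcal F$. The kernels of $\Sigma_\lambda$ and $S_\lambda$ have the same dimension, and one operator is invertible exactly when the other is. This proves the first assertion.

For $x\in\mathcal F$, the number $\Sigma_\lambda[x]$ is the critical value of $S_\lambda[x+z_++z_-]$ over $z_\pm\in\mathcal F^\perp\cap\mathcal H_\pm$. This function is convex in $z_+$ and concave in $z_-$. Hence

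$$
\inf_{z_+}S_\lambda[x+z_+]\le\Sigma_\lambda[x]\le\sup_{z_-}S_\lambda[x+z_-].
$$

Every $z_-$ lies in $\mathcal N$, and every $z_+$ lies in $\mathcal P$. So $\Sigma_{\lambda_1}\le0$ on $\mathcal N\cap\mathcal F$, which has dimension at least $\dim\mathcal F_-+n-j$. Likewise $\Sigma_{\lambda_2}\ge0$ on $\mathcal P\cap\mathcal F$, which has dimension at least $\dim\mathcal F_+-n'$.

Order the eigenvalues of $\Sigma_\lambda$ increasingly. If $\dim\mathcal F_-+n'<i\le\dim\mathcal F_-+n-j$, the $i$-th eigenvalue is $\le0$ at $\lambda_1$ and $\ge0$ at $\lambda_2$. Each of these eigenvalues vanishes somewhere in $[\lambda_1,\lambda_2]$. ∎

Put

$$
\mathcal D[\varphi]=\langle|D|\varphi,\varphi\rangle=\frac1{2\pi}\int_\Gamma\int_{\mathbb R}\frac{(\varphi(u+t)-\varphi(u))^2}{t^2}\,dt\,du .
\tag{4.2}
$$

By (2.2), $|\langle K\varphi,R\varphi\rangle|\le\mathcal D[\varphi]$.

**Lemma 6.** *There is an absolute constant $\Lambda\ge2$ with the following property. Call a closed interval* short *if its $du/\rho$-measure is at most $1/\Lambda$. Let $\lambda>0$ and $\varphi\in H^1$. Suppose that $\{\lambda q<\Lambda,\ \varphi\ne0\}$ is covered by non-overlapping short intervals, each containing a zero of $\varphi$. Then*

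$$
\mathcal D[\varphi]\le\tfrac18\|T_\lambda\varphi\|^2 .
$$

*Proof.* Let

$$
I_0=\int\frac{\varphi^2}\rho,\qquad I_1=\int\rho\varphi'^2,\qquad I_2=\int(\lambda q)^2\frac{\varphi^2}\rho .
$$

Apply Poincaré's inequality in the variable $\int du/\rho$ on the short intervals. Elsewhere $\varphi=0$ or $\lambda q\ge\Lambda$. This gives $I_0\le\Lambda^{-2}(I_1+I_2)$.

Since $\rho J=q$ and $|q'|\le q/(3\rho)$, integration by parts gives

$$
\int\rho(T_\lambda\varphi)^2=I_1+I_2-\lambda\int q'\varphi^2\ge I_1+\tfrac12I_2-\tfrac1{18}I_0\ge\tfrac14(I_1+I_2).
$$

As $V\le C/\rho$, we obtain $I_1+I_2\le C\|T_\lambda\varphi\|^2$.

In (4.2) we may restrict to $\rho(u+t)\le\rho(u)$, at the cost of a factor two. Split the remaining integral at $|t|=\rho(u)/\Lambda$.

* Where $|t|\le\rho(u)/\Lambda$, the integrand is at most $\int_0^1\varphi'(u+\theta t)^2d\theta$. Also $|t|\le2\rho(u+\theta t)/\Lambda$, because $|\rho'|\le1$. This part is at most $CI_1/\Lambda$.
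* Elsewhere $|t|$ exceeds both $\rho(u)/\Lambda$ and $\rho(u+t)/\Lambda$. This part is at most $C\Lambda I_0$.

Thus $\mathcal D[\varphi]\le C\Lambda^{-1}\|T_\lambda\varphi\|^2$, and we take $\Lambda$ large. ∎

If $\lambda q_c\ge\Lambda$, the lemma applies to every $\varphi$. Then $\|S_\lambda-R\|\le\frac18$, so $S_\lambda$ is invertible. **This proves Theorem 1(b).**

By (3.1), there are absolute constants $C_0,\lambda_*\ge1$ such that

$$
\{\lambda q<\Lambda\}\subset\{|u|\le C_0\lambda^{-3}\}\subset\{|u|\le1\}\qquad(\lambda\ge\lambda_*).
\tag{4.3}
$$

Cut the middle set into finitely many short intervals, and require $T_\lambda^{-1}m$ to vanish at their endpoints. Lemma 6 then shows that every $\lambda\ge\lambda_*$ is admissible.

## 5. Reduction to the Stokes corner

For $M\ge2$ and $\lambda\ge\lambda_*$ put

$$
r_0=M\nu,\qquad r_1=\frac1{M\lambda^3},\qquad L=L(\lambda)=\log\frac{r_1}{r_0},\qquad Z=\{r_0<|u|<r_1\}.
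$$

Assume $L\ge1$. In $Z$ the wave is close to the corner flow, and the term $\lambda J$ is weak. On each of the two components of $Z$ use the variable $s=\log(|u|/r_0)\in(0,L)$. From now on,

$$
w(s)=e^{-\alpha s}+e^{-\alpha(L-s)}.
$$

Write $m=m_1+m_2$ with $m_1=m\mathbf 1_Z$. Suppose that $m$ has integral zero over each component of $Z$. Then $m_1=\partial_u\chi$, where $\chi$ vanishes off $Z$. Write

$$
\chi=\chi_e(s)+\operatorname{sgn}(u)\chi_o(s),\qquad\text{so that}\qquad m_1=\frac{\chi_e'(s)}u+\frac{\chi_o'(s)}{|u|}.
$$

Here $\chi_e,\chi_o\in H_0^1(0,L)$, and we extend them by zero to $\mathbb R$. Note that the even part of $m_1$ corresponds to $\chi_o$. Put

$$
\mathcal E=\int_0^Lw\,(\chi_e'^2+\chi_o'^2)\,ds .
$$

Let $|D|_{\mathbb R}$ denote $|D|$ on the line. The logarithm maps the half-plane onto a strip of width $\pi$, so

$$
|D|_{\mathbb R}\,\chi=|u|^{-1}\big(\tau_e(D_s)\chi_e+\operatorname{sgn}(u)\,\tau_o(D_s)\chi_o\big),
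\tag{5.1}
$$

where

$$
\tau_e(\xi)=\xi\tanh\frac{\pi\xi}2,\qquad\tau_o(\xi)=\xi\coth\frac{\pi\xi}2 .
$$

Put $p_e=\sqrt3\,\xi^2-\tau_e$ and $p_o=\sqrt3\,\xi^2-\tau_o$. For a symbol $p$, let $p[\,\cdot\,]$ be the quadratic form of $p(D_s)$ on $L^2(\mathbb R,ds)$.

**Proposition 7.** *For every $\delta>0$ there are $M$ and $n_0$, depending only on $\delta$, with the following property. If $\lambda\ge\lambda_*$ and $L\ge1$, there is a closed subspace $\mathcal Y_\lambda\subset\mathcal H$ of codimension at most $n_0$ on which $\chi$ is defined and*

$$
\Big|S_\lambda[m]-(Rm_2,m_2)-2p_o[\chi_o]+2p_e[\chi_e]\Big|\le\tfrac12\|m_2\|^2+\delta\mathcal E .
\tag{5.2}
$$

*Proof.* Let $\varphi=T_\lambda^{-1}m$, and let $n_1$ be a large integer. By (3.1), the set $\{|u|\le C_0\lambda^{-3}\}\setminus Z$ has $du/\rho$-measure at most $C(M)$. Cut it into at most $C(M)$ short intervals. Define $\mathcal Y_\lambda$ by the following conditions.

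1. $\varphi$ vanishes at the endpoints of these intervals, which include $\pm r_0$ and $\pm r_1$.
2. $m$ has integral zero over each component of $Z$.
3. $\chi$ vanishes at the points of $Z$ where $s$ or $L-s$ equals $i/n_1$ for an integer $1\le i\le n_1^2$.

The number of conditions is bounded in terms of $M$ and $n_1$.

Put $\varphi_1=\varphi\mathbf 1_Z$ and $\varphi_2=\varphi-\varphi_1$. Then $\varphi_i\in H^1$ and $T_\lambda\varphi_i=m_i$. By (4.3) and Lemma 6,

$$
\mathcal D[\varphi_2]\le\tfrac18\|m_2\|^2 .
\tag{5.3}
$$

**Step 1: the local term.** We have $(Rm,m)=(Rm_1,m_1)+(Rm_2,m_2)$. By (3.2), $\sqrt3|u|V=1+O(M^{-\alpha}w)$ on $Z$. So for large $M$,

$$
(Rm_1,m_1)=2\int_0^L\frac{\chi_o'^2-\chi_e'^2}{|u|V}\,ds=2\sqrt3\int_0^L(\chi_o'^2-\chi_e'^2)\,ds+O(M^{-\alpha}\mathcal E).
\tag{5.4}
$$

**Step 2: decoupling the nonlocal term.** Put

$$
\mathcal R=\int_Z\varphi_1^2\Big(\frac1{\sinh s}+\frac1{\sinh(L-s)}\Big)\frac{du}{|u|}.
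$$

Since $|u|\le e^{-(L-s)}$ on $Z$, we have $\int\varphi_1^2\,du\le\mathcal R$.

Off the diagonal, $|D|$ has kernel $-j(u-t)$, where $j(u)=\frac1\pi\sum_{n\in\mathbb Z}(u+n\ell)^{-2}$. On the line only $n=0$ occurs. Since $\varphi_1R\varphi_2=0$,

$$
2|\langle|D|\varphi_1,R\varphi_2\rangle|\le\int_Z\int_{\Gamma\setminus Z}j(u-t)\big(\varphi_1(u)^2+\varphi_2(-t)^2\big)\,dt\,du .
$$

The term containing $\varphi_2$ is at most $\mathcal D[\varphi_2]$, because $\varphi_2=0$ on $Z$. The term containing $\varphi_1$ is at most $\mathcal R$, because for $u\in Z$

$$
\pi\int_{\Gamma\setminus Z}j(u-t)\,dt\le\int_{\mathbb R\setminus Z}\frac{dt}{(u-t)^2}=\frac1{|u|}\Big(\frac1{\sinh s}+\frac1{\sinh(L-s)}\Big).
$$

By (2.2) and the Cauchy–Schwarz inequality,

$$
2|\langle(|D|-K)\varphi_1,R\varphi_2\rangle|\le\mathcal R+\mathcal D[\varphi_2].
$$

Finally, on functions supported in $Z\subset[-\frac12,\frac12]$, the forms of $K$ and $|D|_{\mathbb R}$ differ by a uniformly $L^2$-bounded form. This follows from (2.2), the formula for $j$, and $\ell\ge2$. Altogether, using (5.3),

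$$
\big|\langle K\varphi,R\varphi\rangle-\langle|D|_{\mathbb R}\varphi_1,R\varphi_1\rangle\big|\le3\mathcal D[\varphi_2]+C\mathcal R\le\tfrac38\|m_2\|^2+C\mathcal R .
\tag{5.5}
$$

**Step 3: removing $\lambda J$.** Let $z$ denote either $s$ or $L-s$. The Cauchy–Schwarz inequality and condition 3 give

$$
\chi^2\le2ze^{\alpha z}\mathcal E,\qquad\text{and also}\qquad\chi^2\le2n_1^{-1}e^{\alpha z}\mathcal E\quad\text{if }z\le n_1 .
\tag{5.6}
$$

The difference $\zeta=\varphi_1-\chi$ vanishes at $s=0$ and $s=L$. It satisfies

$$
\zeta_s=-\lambda uJ\,(\zeta+\chi),\qquad|\lambda uJ|\le C\lambda|u|^{1/3}=CM^{-1/3}e^{-(L-s)/3}.
$$

Gronwall's inequality from $s=0$, together with (5.6) and $\alpha\le\frac16$, gives

$$
|\zeta|+|\zeta_s|\le CM^{-1/3}\mathcal E^{1/2}e^{-(L-s)/5}.
\tag{5.7}
$$

In particular $\zeta^2\le CM^{-2/3}z\,\mathcal E$ for both choices of $z$. Combining this with (5.6), we get

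$$
\mathcal R\le C\big(M^{-2/3}+\omega(n_1)\big)\mathcal E,
\tag{5.8}
$$

where

$$
\omega(n)=\int_0^n\frac{\min(z,1/n)\,e^{\alpha z}}{\sinh z}\,dz+\int_n^\infty\frac{ze^{\alpha z}}{\sinh z}\,dz\longrightarrow0\qquad(n\to\infty).
$$

The symbols $\tau_e,\tau_o$ are holomorphic and $O(1+|\xi|)$ on $|\operatorname{Im}\xi|\le\frac16$. Use (5.1) and shift the contour in Plancherel's formula, which is allowed because the functions have compact support in $s$. This gives

$$
\big|\langle|D|_{\mathbb R}\zeta,R(2\chi+\zeta)\rangle\big|\le C\,\|e^{(L-s)/6}\zeta\|_{H^1(ds)}\,\|e^{-(L-s)/6}(2\chi+\zeta)\|_{L^2(ds)},
$$

with norms taken over both components of $Z$. By (5.6) and (5.7), the right side is at most $CM^{-1/3}\mathcal E$. Therefore

$$
\langle|D|_{\mathbb R}\varphi_1,R\varphi_1\rangle=2\tau_e[\chi_e]-2\tau_o[\chi_o]+O(M^{-1/3}\mathcal E).
\tag{5.9}
$$

Insert (5.4), (5.5), (5.8) and (5.9) in (4.1), and take $M$ and $n_1$ large. ∎

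## 6. Proof of Theorem 1(a)

We first compare the symbols with those of differential operators.

**Lemma 8.** *There are $c_1,c_2>0$ such that for all real $\xi$,*

$$
p_e(\xi)\ge\big(\sqrt3-\tfrac\pi2\big)\xi^2,\qquad c_1(\xi^2-\kappa^2)\le p_o(\xi)\le c_2\,\xi^2(\xi^2-\kappa^2).
$$

*Proof.* The first bound follows from $|\tanh x|\le|x|$. The expansions

$$
\tau_e=\frac4\pi\sum_{n\ge1}\frac{\xi^2}{\xi^2+(2n-1)^2},\qquad\tau_o=\frac2\pi+\frac4\pi\sum_{n\ge1}\frac{\xi^2}{\xi^2+4n^2}
$$

show that both symbols are increasing concave functions of $\xi^2$. Also $p_o=\xi^2(\sqrt3-1/\tau_e)$, which vanishes at $\xi=\kappa$.

As a function of $\xi^2$, the symbol $p_o$ is convex and negative at $0$. It lies above its tangent at $\kappa^2$, and that tangent has a positive slope $c_1$.

For the upper bound, use $\sqrt3-1/\tau_e\le3(\tau_e-1/\sqrt3)$, and bound the concave function $\tau_e$ by its tangent at $\kappa^2$. ∎

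We also need a consequence of Sturm's oscillation theorem. Suppose $a_1\ge\frac12$ and $|a_1-1|+|a_0-\kappa^2|\le Cw$. Then

$$
\int_0^L(a_1y'^2-a_0y^2)\,ds\ \text{ on }H_0^1(0,L)\ \text{ has }\ \frac{\kappa L}\pi+O(1)\ \text{ negative eigenvalues.}
\tag{6.1}
$$

Indeed, for a solution of $(a_1y')'+a_0y=0$ define the Prüfer angle by $\tan\phi=\kappa y/(a_1y')$. It satisfies

$$
\phi'=\frac\kappa{a_1}\cos^2\phi+\frac{a_0}\kappa\sin^2\phi=\kappa+O(w),
$$

and $\int_0^Lw\le2/\alpha$.

Now apply Proposition 7 with $\delta=\min(c_1/2,\ \sqrt3-\pi/2)>0$. This fixes $M$ and $n_0$ as absolute constants. Let $\lambda\ge\lambda_*$ with $L(\lambda)\ge1$, and note that $w\le2$.

**A nonnegative subspace.** Let $m\in\mathcal Y_\lambda\cap\mathcal H_+$. Then $\chi_e=0$ and $(Rm_2,m_2)=\|m_2\|^2$. By (5.2) and Lemma 8,

$$
S_\lambda[m]\ge\int_0^L\big((2c_1-\delta w)\chi_o'^2-2c_1\kappa^2\chi_o^2\big)\,ds .
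$$

By (6.1), $S_\lambda\ge0$ on a closed subspace of $\mathcal H_+$ of codimension at most $\kappa L(\lambda)/\pi+C$.

**A nonpositive subspace.** Consider the form

$$
Q[\gamma]=\int_0^L\big(2c_2(\gamma'^2-\kappa^2\gamma^2)+\delta w\gamma^2\big)\,ds,\qquad\gamma\in H_0^1(0,L).
$$

Let $E\subset\mathcal H_+$ consist of the functions $\mathbf 1_Z\,\gamma(s)/|u|$, with $\gamma$ in the negative spectral subspace of $Q$. By (6.1), $\dim E\ge\kappa L(\lambda)/\pi-C$.

Let $m\in\mathcal Y_\lambda\cap(E\oplus\mathcal H_-)$. Then $m_2$ is odd, and $\chi_o'=\gamma$ for one of these $\gamma$. In particular $\chi_o\in H^2(\mathbb R)$. Lemma 8 gives

$$
2p_e[\chi_e]\ge\delta\int w\chi_e'^2,\qquad2p_o[\chi_o]+\delta\int w\chi_o'^2\le Q[\gamma].
$$

By (5.2), $S_\lambda[m]\le-\frac12\|m_2\|^2+Q[\gamma]\le0$. So $S_\lambda\le0$ on a closed subspace of codimension at most $n_0$ in $E\oplus\mathcal H_-$.

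**Conclusion.** Suppose $\lambda_*\le\lambda_1\le\lambda_2$ and $L(\lambda_2)\ge1$. Use the nonpositive subspace at $\lambda_1$ and the nonnegative subspace at $\lambda_2$. Lemma 5 gives

$$
N([\lambda_1,\lambda_2])\ge\frac\kappa\pi\big(L(\lambda_1)-L(\lambda_2)\big)-C=\frac{3\kappa}\pi\log\frac{\lambda_2}{\lambda_1}-C .
$$

This covers the range $[\lambda_*,(eM^2)^{-1/3}\varepsilon^{-1}]$. In our units the range in the theorem is $[\frac13,\frac1{3\varepsilon}]$. The part not covered has bounded logarithmic length, so it is absorbed by increasing $C$. ∎

## 7. Proof of Theorem 2

Constants may now depend on the wave and on $\sigma$. We construct the solution as a Lyapunov–Poincaré series. Although (1.1) is quasilinear, no derivatives are lost, because the resolvent of $A$ gains a full derivative uniformly along the real axis. (For invariant manifolds of capillary waves, see [20].) Let $\sigma\in\{\frac32,\frac52,\dots\}$.

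**Step 1: analyticity.** The map $U\mapsto F(U_*+U)$ is analytic from a neighbourhood of $0$ in $X^{\sigma+1}$ to $X^\sigma$. We recall the standard argument.

Extend the two components of $U$ linearly to functions $\tilde\eta,\tilde\psi\in H^{\sigma+3/2}$ on the steady fluid domain, supported near the surface. Pull back by $(x,y)\mapsto(x,y+\tilde\eta)$. The potential becomes $\Phi_*+\tilde\psi+\Phi_1$, where $\Phi_1$ vanishes on the surface and

$$
\operatorname{div}\big((I+\mathsf P)\nabla(\Phi_*+\tilde\psi+\Phi_1)\big)=0 .
$$

The matrix $\mathsf P$ depends analytically on $U$ in the algebra $H^{\sigma+1/2}$, and it vanishes at $U=0$. Elliptic regularity and a Neumann series show that $\nabla\Phi_1\in H^{\sigma+1/2}$ is analytic in $U$. Taking traces proves the claim.

Thus

$$
F(U_*+U)=AU+\sum_{k\ge2}F_k(U,\dots,U),
$$

with $k$-linear maps $F_k:(X^{\sigma+1})^k\to X^\sigma$ of norm at most $C^k$.

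**Step 2: the resolvent.** In the variables of §2, the resolvent equation at $\mu>0$ reads

$$
T_\mu f-K\varphi=h_1,\qquad T_\mu\varphi+Vf=h_2 .
\tag{7.1}
$$

With $m=T_\mu\varphi$, this is equivalent to $RS_\mu m=h_2-VT_\mu^{-1}h_1$. If $\mu$ is admissible and is not an eigenvalue, Lemma 5 gives a unique solution. Bootstrapping first in the second equation of (7.1), then in the first, shows that $(\mu-A)^{-1}:X^\sigma\to X^{\sigma+1}$ is bounded. The same bootstrap shows that eigenfunctions lie in every $X^\sigma$.

For $\mu\ge1$, (2.5) gives

$$
\|\varphi\|_{H^{\sigma+1}}\le C\big(\|f\|_{H^\sigma}+\|h_2\|_{H^\sigma}\big),
$$

$$
\|f\|_{H^{\sigma+1}}+\mu\|f\|_{H^\sigma}\le C\big(\|\varphi\|_{H^{\sigma+1}}+\|h_1\|_{H^\sigma}\big).
$$

For large $\mu$ the term $\|f\|_{H^\sigma}$ is absorbed. So large $\mu$ are not eigenvalues, and $\|(\mu-A)^{-1}\|_{X^\sigma\to X^{\sigma+1}}$ stays bounded as $\mu\to\infty$.

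If $\varepsilon<\varepsilon_0$, Theorem 1 gives an eigenvalue in the admissible range $[\lambda_*,\infty)$. If the wave is periodic, $S_\mu-R$ is compact, so every $\mu>0$ is admissible. In either range the eigenvalues form a relatively closed set, by Lemma 5. Hence there is a largest real eigenvalue $\lambda>0$, and

$$
\sup_{n\ge2}\|(n\lambda-A)^{-1}\|_{X^\sigma\to X^{\sigma+1}}=:C_2<\infty .
$$

**Step 3: the series.** Let $U_1$ be a real eigenfunction for $\lambda$. For $n\ge2$ define

$$
U_n=(n\lambda-A)^{-1}\sum_{k\ge2}\ \sum_{\substack{n_1+\dots+n_k=n\\ n_i\ge1}}F_k(U_{n_1},\dots,U_{n_k}).
$$

These coefficients do not depend on $\sigma$. By induction, $\|U_n\|_{X^{\sigma+1}}$ is at most the $n$-th Taylor coefficient of the solution $y(z)$, $y(0)=0$, of

$$
y=\|U_1\|_{X^{\sigma+1}}\,z+C_2\sum_{k\ge2}C^ky^k .
$$

This solution is analytic near $0$ by the implicit function theorem. So $\mathcal U(z)=\sum_{n\ge1}z^nU_n$ converges for small $z$, and it satisfies $\lambda z\,\mathcal U'=F(U_*+\mathcal U)$. Therefore $U_*+\mathcal U(e^{\lambda t})$ solves (1.1).

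**Step 4: the solution leaves the orbit.** We claim that the surface component $\eta_1$ of $U_1$ is not a multiple of $\eta_*'$.

Otherwise $f=bf_0$ in (2.3) for some real $b$, with $f_0$ as in (2.4). Split $\varphi=\varphi_e+\varphi_o$ into its even and odd parts.

* The even part of the first equation is $f'=K\varphi_e$. So $\varphi_e=b\varphi_0+\text{const}$, and $\varphi_e'=-Vf$.
* The odd part of the second equation is $\varphi_e'+\lambda J\varphi_o=-Vf$. So $\varphi_o=0$.
* The remaining two parts give $\lambda Jf=0$ and $\lambda J\varphi_e=0$.

This contradicts $U_1\ne0$ and proves the claim.

It follows that for small $z\neq0$ the profile $\eta_*+z\eta_1+O(z^2)$ is not a translate $\eta_*(\cdot-b)$. Indeed, equality along a sequence $z\to0$ would force $b=O(z)$, modulo the period, and then $\eta_1\in\mathbb R\eta_*'$.

Fix such a $z_0>0$ inside the disc of convergence in $X^{10}$. The translates of $\eta_*$ form a closed subset of $L^2$, so the profile at $z_0$ has a distance $d_0>0$ from them. The solution

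$$
U(t)=U_*+\mathcal U\big(z_0e^{\lambda(t-T)}\big),\qquad0\le t\le T,
$$

ends at this profile. For every $\sigma$, $\|U(0)-U_*\|_{X^\sigma}\to0$ as $T\to\infty$. ∎

## 8. Proof of Theorem 3

Here $K=|D|$, $\Gamma$ is a circle, and $\varepsilon$ is arbitrary. The Morse index $\mathcal M$ is the number of negative eigenvalues of $|D|-V$ on $L^2(\Gamma)$. The function $V$ is Plotnikov's potential, and this is the index of the steady variational problem [3, 17, 19].

Every $\lambda>0$ is admissible, because $S_\lambda-R$ is compact. By (2.5), $\|S_\lambda-R\|=O(1/\lambda)$ as $\lambda\to\infty$. Hence $S_\lambda\ge0$ on all of $\mathcal H_+$ for large $\lambda$.

Now let $\lambda\to0$. Fourier series in the travel time show that $\partial_uT_\lambda^{-1}\to\Pi$ in operator norm, where $\Pi m=m-J\int m\big/\int J$. Hence $S_\lambda\to S_0$ in norm, with

$$
S_0[m]=(Rm,m)-\langle|D|^{-1}\Pi m,R\,\Pi m\rangle .
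$$

This form does not couple $\mathcal H_+$ and $\mathcal H_-$.

**Odd functions.** On $\mathcal H_-$ we have $S_0=-(1-V|D|^{-1})$. The operator $V|D|^{-1}$ is compact and self-adjoint there. On $(0,\ell/2)$ it has the positive kernel

$$
\frac{V(u)}\pi\log\left|\frac{\sin(\pi(u+t)/\ell)}{\sin(\pi(u-t)/\ell)}\right| .
$$

By (2.3) and (2.4), $|D|f_0=Vf_0$, and $f_0=-q\sin\Theta$ has one sign on $(0,\ell/2)$. By the Perron–Frobenius theorem, $1$ is the largest eigenvalue of $V|D|^{-1}$, and it is simple.

So $S_0$ is uniformly negative on a subspace $\mathcal N_-$ of codimension one in $\mathcal H_-$. It also follows that $|D|-V\ge0$ on odd functions. All negative eigenfunctions of $|D|-V$ are therefore even.

**Even functions.** Let $E$ consist of the functions $m=Vf$, where $f$ lies in the negative spectral subspace of $|D|-V$ and $\int Vf=0$. Then $E\subset\mathcal H_+$ and $\dim E\ge\mathcal M-1$. Since $\langle|D|^{-1}m,m\rangle\ge2\langle m,f\rangle-\langle|D|f,f\rangle$, we have

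$$
S_0[m]\le\langle(|D|-V)f,f\rangle<0\qquad(0\ne m\in E).
$$

Thus $S_\lambda\le0$ on $E\oplus\mathcal N_-$ for small $\lambda>0$. Lemma 5, with $n\ge\mathcal M-1$, $j=1$ and $n'=0$, gives $N((0,\infty))\ge\mathcal M-2$. ∎

## References

1. C. J. Amick, L. E. Fraenkel, J. F. Toland, On the Stokes conjecture for the wave of extreme form, *Acta Math.* 148 (1982).
2. C. J. Amick, J. F. Toland, On solitary water-waves of finite amplitude, *Arch. Ration. Mech. Anal.* 76 (1981); On periodic water-waves and their convergence to solitary waves in the long-wave limit, *Phil. Trans. R. Soc. A* 303 (1981).
3. B. Buffoni, E. N. Dancer, J. F. Toland, The sub-harmonic bifurcation of Stokes waves, *Arch. Ration. Mech. Anal.* 152 (2000).
4. T. J. Bridges, A. Mielke, *Arch. Ration. Mech. Anal.* 133 (1995); M. Berti, A. Maspero, P. Ventura, *Invent. Math.* 230 (2022); H. Q. Nguyen, W. A. Strauss, *Comm. Pure Appl. Math.* 76 (2023); G. Chen, Q. Su, *Comm. Math. Phys.* 402 (2023).
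5. E. Byrnes, B. Deconinck, A. Semenova, S. Dyachenko, Instabilities of finite-depth Stokes waves, arXiv:2612.00349.
6. B. Deconinck, S. Dyachenko, A. Semenova, Self-similarity and recurrence in stability spectra of near-extreme Stokes waves, *J. Fluid Mech.* 995 (2024).
7. S. Dyachenko, R. Marangell, D. E. Pelinovsky, Recurrent bifurcations of stability spectra for steep Stokes waves in a deep fluid, arXiv:2604.12269.
8. S. Dyachenko, D. E. Pelinovsky, Bifurcations of unstable eigenvalues for Stokes waves derived from conserved energy, *Physica D* 483 (2025).
9. M. Grillakis, Linearized instability for nonlinear Schrödinger and Klein–Gordon equations, *Comm. Pure Appl. Math.* 41 (1988); C. K. R. T. Jones, Instability of standing waves for non-linear Schrödinger-type equations, *Ergodic Theory Dynam. Systems* 8* (1988).
10. G. Keady, J. Norbury, On the existence theory for irrotational water waves, *Math. Proc. Cambridge Philos. Soc.* 83 (1978).
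11. A. O. Korotkevich, P. M. Lushnikov, A. Semenova, S. A. Dyachenko, Superharmonic instability of Stokes waves, *Stud. Appl. Math.* 150 (2023).
12. D. Lannes, Well-posedness of the water-waves equations, *J. Amer. Math. Soc.* 18 (2005).
13. Z. Lin, Instability of large solitary water waves, arXiv:0803.0339.
14. M. S. Longuet-Higgins, M. J. H. Fox, Theory of the almost-highest wave. Part 2, *J. Fluid Mech.* 85 (1978).
15. M. S. Longuet-Higgins, M. Tanaka, On the crest instabilities of steep surface waves, *J. Fluid Mech.* 336 (1997).
16. F. Natali, D. E. Pelinovsky, S. Wang, Instability of the peaked traveling wave in a local model for shallow water waves, arXiv:2503.15071.
17. P. I. Plotnikov, Nonuniqueness of solutions of the problem of solitary waves and bifurcation of critical points of smooth functionals, *Math. USSR Izv.* 38 (1992).
18. P. G. Saffman, The superharmonic instability of finite-amplitude water waves, *J. Fluid Mech.* 159 (1985).
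19. E. Shargorodsky, An estimate for the Morse index of a Stokes wave, arXiv:1203.5811.
20. J. Shatah, C. Zeng, Invariant manifolds for capillary waves and a class of quasilinear PDEs, arXiv:2602.17844.
21. M. Tanaka, The stability of steep gravity waves, *J. Phys. Soc. Japan* 52 (1983); The stability of solitary waves, *Phys. Fluids* 29 (1986).
22. J. F. Toland, On the existence of a wave of greatest height and Stokes's conjecture, *Proc. R. Soc. A* 363 (1978).
23. E. Varvaruca, Singularities of Bernoulli free boundaries, *Comm. Partial Differential Equations* 31 (2006); see also On the existence of extreme waves and the Stokes conjecture with vorticity, arXiv:0707.2224.
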